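\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.15in]{geometry}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\sR}{\mathsf{R}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\dv}{div}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{assumption}{Assumption}
\newtheorem{question}{Question}

\begin{document}
\title{Maximum entropy, Young diagrams and nilpotent groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a complete asymptotic expansion for the number of Young diagrams in a rectangle with prescribed two-dimensional moments. More generally, we count the words of length $n$ that represent a given element of a torsion-free nilpotent group, on the large deviation scale. The growth rate is the value of a maximum entropy problem which is in general not convex. The expansion holds wherever this value is twice continuously differentiable, and we prove that it is so on an open dense subset of the feasible region. This gives sharp local large deviation asymptotics for every finitely supported random walk on such a group.
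\end{abstract}

\maketitle

\section{Introduction}

A Young diagram inside a rectangle is cut out by a lattice path, that is, by a word in two letters. When only the rectangle is prescribed, the diagrams are counted by Stirling's formula:
\begin{equation}\label{eqStirling}
\binom{n}{\alpha n}=\frac{1+o(1)}{\sqrt{2\pi\alpha(1-\alpha)n}}\;e^{-n(\alpha\log\alpha+(1-\alpha)\log(1-\alpha))}\,.
\end{equation}
Tak\'acs~\cite{Tak} found the analogous formula when the area is also prescribed and is nearly typical, and Melczer, Panova and Pemantle~\cite{MPP} treated general areas. McKinley, Michelen and Perkins~\cite{MMP} counted partitions with several prescribed power sums. Following Barvinok and Hartigan~\cite{BH}, they explained such formulas by Jaynes' principle. The exponent is the largest entropy of a distribution that meets the constraints on average, and the prefactor comes from a local central limit theorem for that distribution.

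This method depends on linearity. Power sums are linear in the multiplicities of the parts, so the maximum entropy distribution is a product measure and the optimization is convex. Linearity is lost once rows and columns are constrained together, and the principle can then give the wrong exponent. Consider diagrams in a square, and prescribe the area and the centre of mass. No diagram fills half the square and has its centre of mass near the centre of the square. But these constraints are met on average by a distribution that is usually the empty or the full diagram and occasionally a uniformly random one. Its entropy is of order $n$.

Here we extend the method to such non-linear constraints. The structure that replaces linearity is a group law: the moments of a concatenation of two paths are polynomials in the moments of the pieces. Counting diagrams with given moments therefore means counting words with a given value in a nilpotent group. We treat this problem for all finitely generated torsion-free nilpotent groups.

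In probabilistic language, we estimate the probability that a random walk is at a given point at distance of order $n$. The typical range is well understood, through the local limit theorems of Alexopoulos~\cite{Al}, Diaconis and Hough~\cite{DH}, and B\'enard and Breuillard~\cite{BB}. At distance of order $n$, Baldi and Caramellino~\cite{BC} proved a large deviation principle, which gives logarithmic asymptotics for macroscopic sets. To our knowledge, asymptotic formulas on this scale were known only in the abelian case and for special walks, such as the one behind~\cite{MPP}. The closest general result is continuous: Ben Arous~\cite{BA} expanded hypoelliptic heat kernels away from the cut locus. Our main theorem is a lattice counterpart of his.

The proof has three steps. First, we repair Jaynes' principle by constraining the variance of the statistics as well as their mean. This is the Gaussian ensemble of statistical mechanics~\cite{CETT}. Second, we compute its partition function for complex multipliers, by a WKB expansion in the spirit of Fleming~\cite{Fl}. Third, we bound the remaining Fourier coefficients. This is the arithmetic part of the problem, and it has no continuous analogue. As in~\cite{DH,BB} we make local changes to the word. We choose them to insert a group element whose depth in the lower central series is matched to the frequency.

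\subsection{Main results}

Fix $D\ge1$ and positive integer weights $\omega_0=1,\omega_1,\dots,\omega_D$, and put $Q=\omega_1+\dots+\omega_D$. Let $\Gamma$ be the set $\Z^{1+D}$ with a group law
\begin{equation}\label{eqLaw}
(xy)_i=x_i+y_i+P_i(x,y)\,.
\end{equation}
Here $P_i$ is a polynomial, each monomial of which involves both $x$ and $y$ and has weighted degree at most $\omega_i$. Let $s_1,\dots,s_q$ generate $\Gamma$ as a group and have $0$th coordinate $1$. Fix $\mu_1,\dots,\mu_q>0$. A word $w=w_1\cdots w_n$ has \emph{value} $g(w)=s_{w_1}\cdots s_{w_n}$ and weight $\mu(w)=\mu_{w_1}\cdots\mu_{w_n}$. We study
\[
p(g)=\sum_{w:\,g(w)=g}\mu(w)\,.
\]
All words in this sum have length $g_0$. If every $\mu_a$ is $1$, then $p(g)$ is their number.

Write $\delta_tx=(t^{\omega_i}x_i)_i$ and $\bar g=\delta_{1/n}g$. Keeping only the terms of top weighted degree in~\eqref{eqLaw} gives a group law $*$ on $\R^{1+D}$. Its Lie algebra is graded, $\fg=\bigoplus_r\fg_r$, where $\fg_r$ is spanned by the coordinates of weight $r$. We assume that $\fg_1$ generates $\fg$. This setting includes the following cases.
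\begin{itemize}
\item \emph{Random walks.} Consider a walk with steps $t_1,\dots,t_q$ and probabilities $\mu_a$ on a torsion-free nilpotent group $N$. Let $\Gamma\le\Z\times N$ be generated by the elements $s_a=(1,t_a)$. Mal'cev coordinates adapted to the isolators of the lower central series put $\Gamma$ in the above form~\cite{Hall,Pan}. Then $p$ gives the transition probabilities of the walk.
\item \emph{Subword counts.} Let $\Gamma$ be free nilpotent of class $k$. By Magnus' theorem~\cite{MKS}, two words have the same value exactly when each pattern of length at most $k$ occurs equally often in both as a subsequence.
\item \emph{Moments of Young diagrams.} These are described before Corollary~\ref{corYoung}.
\end{itemize}

After rescaling by $\eps=1/n$, appending the letter $a$ is the polynomial map
\begin{equation}\label{eqStep}
S_a^\eps(x):=\delta_\eps\big((\delta_{1/\eps}x)\,s_a\big)=x+\eps V_a(x)+\eps^2V_a'(x)+\cdots\,.
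\end{equation}
Here $V_a$ is the left-invariant vector field for $*$ whose value at $0$ is the weight-one part $e_a$ of $s_a$. A \emph{control} is a measurable function $u$ from a time interval to the probability vectors in $\R^q$. Its path $\gamma_u$ solves $\dot\gamma=\sum_au_aV_a(\gamma)$ with $\gamma(0)=0$. With $h(u)=\sum_au_a\log(\mu_a/u_a)$, the maximum entropy problem is
\begin{equation}\label{eqM}
M(x)=\max_u\int_0^{x_0}h(u(t))\,dt\qquad\text{subject to}\quad\gamma_u(x_0)=x\,.
\end{equation}
We put $M(x)=-\infty$ if there is no such control. We identify $\alpha\in\R^D$ with $(1,\alpha)$, and call $\cF=\{\alpha:M(\alpha)>-\infty\}$ the \emph{feasible region}. Our only assumption is that there is no phase transition at $\alpha$.

\begin{assumption}\label{assTame}
$M$ is finite and twice continuously differentiable on a neighborhood of $\alpha$ in $\R^D$.
\end{assumption}

We call such a point \emph{tame}.

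\begin{theorem}\label{thmMain}
There are real-analytic functions $c_0>0,c_1,c_2,\dots$ on the set of tame points such that, for every $m$,
\[
p(g)=\frac{e^{nM(\alpha)}}{n^{Q-D/2}}\left(c_0(\alpha)+\frac{c_1(\alpha)}{n}+\dots+\frac{c_m(\alpha)}{n^m}+O(n^{-m-1})\right).
\]
This holds uniformly over $g\in\Gamma$ with $g_0=n$ and $\alpha=\bar g$ in a compact set of tame points.
\end{theorem}

\begin{theorem}\label{thmDense}
The tame points form an open dense subset of $\cF$, and $M$ is real-analytic there.
\end{theorem}

The constant $c_0$ is found by solving an ordinary differential equation. Let
\[
K(x,\lambda)=\log\sum_a\mu_ae^{\lambda\cdot V_a(x)}\,.
\]
For $y,\beta\in\R^D$, the \emph{extremal with data} $(y,\beta)$ is the solution of
\[
\dot x=\partial_\lambda K,\qquad\dot\lambda=-\partial_xK,\qquad x(1)=(1,y),\qquad\lambda(1)=(\lambda_0,-\beta),
\]
where $\lambda_0$ is chosen to make $K=0$. Its control is $u_a=\mu_ae^{\lambda\cdot V_a(x)}$, and we write $x(t)=(t,\xi_t(y,\beta))$. For tame $\alpha$, problem~\eqref{eqM} is solved by the extremal with data $(\alpha,\nabla M(\alpha))$. Along that extremal,
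\begin{equation}\label{eqC}
c_0(\alpha)=\frac{e^{\kappa}}{\sqrt{(2\pi)^D\det\partial_\beta\xi_0}}\,,\qquad
\kappa=\int_0^1\sum_au_a\,\lambda\cdot\Big(V_a'-\tfrac12(V_a\cdot\nabla)V_a\Big)\,dt\,.
\end{equation}
For binomial coefficients, $\kappa=0$ and $\partial_\beta\xi_0=\alpha(1-\alpha)$, and we recover~\eqref{eqStirling}.

We return to diagrams. A word in the letters $R$ and $U$ is a path from the origin to a point $(X,Y)$, with $X+Y=n$. The cells to its left form a Young diagram in the $X\times Y$ rectangle. We label each cell by its lower left corner. Let $J\subset\Z_{\ge0}^2$ be finite and closed under decreasing either coordinate, and put
\[
m_{kl}=\sum_{\text{cells }(i,j)}\binom ik\binom jl\qquad\text{for }(k,l)\in J\,.
\]
Prescribing these numbers is the same as prescribing the moments $\sum i^kj^l$. The binomial basis removes all congruence conditions.

\begin{cor}\label{corYoung}
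The number of diagrams with given $X$, $Y$ and $(m_{kl})_{(k,l)\in J}$ is
\[
\big(c_0(\alpha)+O(1/n)\big)\frac{e^{nM(\alpha)}}{n^{b(J)}}\,,\qquad b(J)=\frac12+\sum_{(k,l)\in J}\Big(k+l+\frac32\Big),
\]
where $\alpha=\big(Y/n,(m_{kl}/n^{k+l+2})\big)$. This holds locally uniformly on an open dense subset of $\cF$. If $J=\{(k,0):k<d\}$, it holds on the whole interior of $\cF$.
\end{cor}

The last case prescribes the first $d$ power sums of the parts. It answers Question~2 of~\cite{MMP} for consecutive power sums and strictly feasible moments. Adding the pairs $(0,l)$ to $J$ also prescribes power sums of the conjugate partition.

\subsection{Limit shapes}

For tame $\alpha$, the maximizer $u_\alpha$ in~\eqref{eqM} is unique, and it describes a typical word.

\begin{theorem}\label{thmShape}
Suppose that $g_0=n$ and that $\bar g$ tends to a tame point $\alpha$. Choose a word $w$ of value $g$ with probability $\mu(w)/p(g)$. For each $\eta>0$, with probability $1-e^{-\Omega(n)}$,
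\[
\max_{i\le n}\big|\bar g(w_1\cdots w_i)-\gamma_{u_\alpha}(i/n)\big|<\eta\,.
\]
\end{theorem}

\subsection{Remarks on Assumption~\ref{assTame}}

Not every point is tame. For the simple random walk on the Heisenberg group and a non-zero central target, an optimal path is a loop, and changing its starting point gives another one. We can still find the order of magnitude at many non-tame points. Call a control $u$ on $[0,1]$ \emph{regular} if the derivative at $u$ of the endpoint map $\Phi(u)=\gamma_u(1)$ is onto $\R^D$.

\begin{theorem}\label{thmCut}
Let $\alpha\in\cF$, and suppose that every maximizer for $M(\alpha)$ is the regular control of an extremal. Then there are a rational $\varrho\in[0,D/2]$ and an integer $k\ge0$ such that
\[
p(g)\asymp n^{D-Q-\varrho}(\log n)^ke^{nM(\alpha)}
\]
whenever $g_0=n$ is large and $\bar g=\alpha+O(1/n)$.
\end{theorem}

We do not treat the remaining points, whose maximizers are the analogue of abnormal geodesics. Nor do we settle the following question, which resembles the minimizing Sard problem of sub-Riemannian geometry.

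\begin{question}
Is Lebesgue almost every point of $\cF$ tame?
\end{question}

\subsection{Organization and notation}

Section~\ref{secEntropy} studies problem~\eqref{eqM} and gives an exact formula for $p(g)$. Section~\ref{secZ} estimates the partition function in that formula. Section~\ref{secCLT} completes the proof of Theorem~\ref{thmMain}. Section~\ref{secShape} proves Theorems~\ref{thmShape} and~\ref{thmCut}, and Section~\ref{secDense} proves Theorem~\ref{thmDense} and Corollary~\ref{corYoung}.

Vectors in $\R^D$ pair with the last $D$ coordinates of vectors in $\R^{1+D}$. We write $\fg^0$ and $\fg^0_r$ for the subspaces of $\fg$ and $\fg_r$ on which the $0$th coordinate vanishes. Thus $\fg_1^0$ is spanned by the differences $e_a-e_b$. The derivative at $0$ of $y\mapsto y*x$ is $\sR_x$. It is invertible and preserves each $\fg_{>r}$. The distance from $t$ to the nearest integer is $\|t\|$. The positive constants $c$ and $C$ may change from line to line.

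\section{Maximum entropy distributions}\label{secEntropy}

\subsection{The variational problem}

Each component of $V_a$ depends only on coordinates of lower weight. So $V_a$ is divergence free, extremals exist for all time, and $\gamma_u$ is obtained from $u$ by iterated integration. In particular $\gamma_u$ is polynomial in $u$, and weak convergence of controls implies uniform convergence of paths.

The controls on $[0,1]$ form a weakly compact set. On it, $H(u)=\int_0^1h(u)$ is bounded, concave and weakly upper semicontinuous. Hence the maximum in~\eqref{eqM} is attained, $\cF$ is compact, and $M$ is upper semicontinuous and bounded on $\cF$. Rescaling and concatenating paths give
\[
M(\delta_tx)=tM(x)\quad(t>0),\qquad M(x*y)\ge M(x)+M(y)\,.
\]

\begin{lemma}\label{lemCrude}
If $\delta_{1/n}g^{(n)}\to x$, then $\limsup n^{-1}\log p(g^{(n)})\le M(x)$.
\end{lemma}
\begin{proof}
Cut each word of value $g^{(n)}$ into $\lfloor\log n\rfloor$ nearly equal pieces, and record the letter frequencies in each piece. There are $e^{o(n)}$ possible records. View the record of greatest total weight as a piecewise constant control $u_n$, in which each letter takes time $1/n$. By the entropy bound for multinomial coefficients, its weight is at most $\exp(n\int h(u_n))$. By~\eqref{eqStep} and Gronwall's inequality, the endpoint of $\gamma_{u_n}$ tends to $x$. The lemma follows from upper semicontinuity.
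\end{proof}

Only polynomially many $g$ have $\bar g$ in a given compact set $E$. So for continuous $f$ the lemma gives
\begin{equation}\label{eqCrude}
\sum_{\bar g\in E}p(g)e^{nf(\bar g)}\le\exp\Big(n\max_E(M+f)+o(n)\Big).
\end{equation}
The same reasoning applies to sums over pairs of group elements.

The flow of a control $u$ from time $t$ to time $1$ is right multiplication by $\gamma_u(t)^{-1}*\Phi(u)$. Therefore, for variations $v$ with $\sum_av_a=0$,
\begin{equation}\label{eqDeriv}
D\Phi(u)v=\int_0^1\sum_av_a(t)\,\sR_{\Phi(u)}\Ad_{\gamma_u(t)}e_a\,dt\,.
\end{equation}
So $u$ is regular if and only if the spaces $\Ad_{\gamma_u(t)}\fg_1^0$ span $\fg^0$. For $\beta\in\R^D$ put
\[
(T_u\beta)_a(t)=\beta\cdot\sR_{\Phi(u)}\Ad_{\gamma_u(t)}e_a\,,
\]
and regard $T_u\beta$ as a continuous function from $[0,1]$ to $\R^q/\R\mathbf 1$. Regularity also means that $T_u$ is injective.

Let $\lambda$ solve the adjoint of the linearized flow of $u$, with $\lambda(1)=(\lambda_0,-\beta)$. Then $\lambda\cdot V_a(\gamma_u)=\lambda_0-(T_u\beta)_a$. Hence $u$ is the control of the extremal with data $(\Phi(u),\beta)$ if and only if
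\begin{equation}\label{eqEL}
\big(\log(u_a/\mu_a)\big)_a=-T_u\beta\quad\text{in }\R^q/\R\mathbf 1\text{, for almost every }t.
\end{equation}

\begin{lemma}\label{lemMinorant}
Let $u$ be regular, with components bounded away from $0$. Then near $\Phi(u)$ there is a smooth function $f\le M$ with $f(\Phi(u))=H(u)$.
\end{lemma}
\begin{proof}
Choose bounded variations $v_1,\dots,v_D$ whose images under~\eqref{eqDeriv} form a basis. Invert $s\mapsto\Phi(u+\sum s_jv_j)$ near $s=0$, and let $f$ be the entropy of the resulting control.
\end{proof}

Call $\alpha\in\cF$ \emph{exposed} if it maximizes $M-\phi$ for some quadratic polynomial $\phi$. Since $M$ is bounded on $\cF$, it is enough that a $C^2$ function touches $M$ from above near $\alpha$. Exposed points are dense in $\cF$, as one sees by maximizing $M(y)-C|y-y_0|^2$ with $C$ large.

\begin{lemma}\label{lemEL}
If $\alpha$ maximizes $M-\phi$, then the maximizer $u_\alpha$ for $M(\alpha)$ is unique. It is the control of the extremal with data $(\alpha,\nabla\phi(\alpha))$.
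\end{lemma}
\begin{proof}
Any maximizer $u$ maximizes $H-\phi\circ\Phi$ over all controls. Put $\beta=\nabla\phi(\alpha)$. Compare $u$ with $u+s(u'-u)$ as $s\downarrow0$, using concavity of $H$ and~\eqref{eqDeriv}. This shows that $u'=u$ maximizes $H(u')-\int\sum_au'_a(T_u\beta)_a$. Maximizing pointwise in $t$ gives~\eqref{eqEL}.
\end{proof}

\subsection{A field of extremals}

Let $\alpha$ be exposed, and write $\gamma=\gamma_{u_\alpha}$. Adding $|y-\alpha|^2$ to $\phi$, we may assume that
\begin{equation}\label{eqTouch}
M(y)-\phi(y)\le M(\alpha)-\phi(\alpha)-|y-\alpha|^2\qquad\text{for all }y.
\end{equation}

\begin{lemma}\label{lemField}
For each $\tau\in[0,1]$, the map $y\mapsto\xi_\tau(y,\nabla\phi(y))$ has invertible derivative at $\alpha$.
\end{lemma}
\begin{proof}
Suppose the derivative kills $v\ne0$. Let $x^s$ and $u^s$ be the path and control of the extremal with data $(\alpha+sv,\nabla\phi(\alpha+sv))$. Then $x^s(\tau)=\gamma(\tau)+O(s^2)$.

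Start at $x$ at time $\tau$ and follow $u^s$. Let $I(x,s)$ be $\int_\tau^1h(u^s)$ minus the value of $\phi$ at the endpoint. This is a smooth function. The extremal equations give $\partial_sI(x,s)=0$ at $x=x^s(\tau)$. Hence $\partial_sI(\gamma(\tau),s)=O(s^2)$, and $I(\gamma(\tau),s)=I(\gamma(\tau),0)+O(s^3)$.

Now follow $u_\alpha$ until time $\tau$ and $u^s$ afterwards. This control ends at $\alpha+sv+O(s^2)$, and its value of $H-\phi\circ\Phi$ is within $O(s^3)$ of the maximum. That contradicts~\eqref{eqTouch}.
\end{proof}

Put $\phi_z(y)=\phi(y)-z\cdot y$. Let $\zeta\in\R^D$ be small. By the lemma, the extremals with data $(y,\nabla\phi_\zeta(y))$, for $y$ near $\alpha$, foliate a neighborhood of $\gamma$. For $x$ in this neighborhood, put $W_\zeta(x)=\int_{x_0}^1h(u)-\phi_\zeta(y)$, computed along the extremal through $x$. This function is real-analytic in $(x,\zeta)$. By the method of characteristics, $\nabla W_\zeta=\lambda$ along these extremals, and
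\begin{equation}\label{eqHJ}
\sum_a\mu_ae^{V_aW_\zeta}=1,\qquad W_\zeta(1,y)=-\phi_\zeta(y)\,.
\end{equation}

By~\eqref{eqTouch}, any maximizer $y$ of $M-\phi_\zeta$ has $|y-\alpha|\le|\zeta|$. By Lemma~\ref{lemEL}, it satisfies $\xi_0(y,\nabla\phi_\zeta(y))=0$. So it is unique, say $y=y(\zeta)$, and
\begin{equation}\label{eqLambda}
\Lambda(\zeta):=\max(M-\phi_\zeta)=W_\zeta(0),\qquad\nabla\Lambda(\zeta)=y(\zeta)\,.
\end{equation}

\begin{lemma}\label{lemTame}
A point $\alpha$ is tame if and only if it is exposed and $u_\alpha$ is regular. In that case $M$ is real-analytic near $\alpha$, and $\nabla^2\Lambda=(\nabla^2\phi-\nabla^2M)^{-1}$ is positive definite for small $\zeta$.
\end{lemma}
\begin{proof}
Suppose $\alpha$ is tame. Then every nearby $y$ is exposed, and $u_y$ is the control of the extremal with data $(y,\nabla M(y))$. So $u_y$ is $C^1$ in $y$. Differentiating $\Phi(u_y)=y$ shows that $u_\alpha$ is regular.

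Conversely, suppose $\alpha$ is exposed and $u_\alpha$ is regular. Take $f$ from Lemma~\ref{lemMinorant}. The smooth function $f-\phi$ has a maximum at $\alpha$, so $M(y)-\phi(y)\ge\Lambda(0)-C|y-\alpha|^2$ near $\alpha$. This gives $\Lambda(\zeta)\ge\Lambda(0)+\zeta\cdot\alpha+c|\zeta|^2$, so $\nabla^2\Lambda(0)$ is positive definite. Thus $\zeta\mapsto y(\zeta)$ is a local analytic diffeomorphism, and $M(y(\zeta))=\Lambda(\zeta)+\phi_\zeta(y(\zeta))$ is analytic. Differentiating $\zeta=\nabla\phi(y)-\nabla M(y)$ gives the formula for the Hessian.
\end{proof}

\subsection{The exact formula}

Until the end of Section~\ref{secCLT}, we fix a tame $\alpha$ and a polynomial $\phi$ as in~\eqref{eqTouch}. All estimates are uniform in real $\zeta$ with $|\zeta|\le\rho$, where $\rho>0$ is a small constant. For $z\in\mathbb{C}^D$ define
\[
Z_n(z)=\sum_{|w|=n}\mu(w)e^{-n\phi_z(\bar g(w))},\qquad\nu(w)=\frac{\mu(w)e^{-n\phi_\zeta(\bar g(w))}}{Z_n(\zeta)}\,.
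\]
When every $\mu_a$ is $1$, the measure $\nu$ has the largest entropy among all distributions with the same first and second moments of $\bar g(w)$. If $\bar g=y(\zeta)$, then by~\eqref{eqLambda},
\begin{equation}\label{eqExact}
p(g)=e^{nM(\bar g)}\cdot e^{-n\Lambda(\zeta)}Z_n(\zeta)\cdot\nu\{w:g(w)=g\}\,.
\end{equation}
The points $y(\zeta)$ fill a neighborhood of $\alpha$, so it is enough to prove Theorem~\ref{thmMain} for such $g$.

\section{Asymptotics of $Z_n$}\label{secZ}

A function that is real-analytic in $\zeta$ on a compact set extends holomorphically to $z=\zeta+i\vartheta$ for small $\vartheta$. We use this for $W$, for $\Lambda$ and for the amplitudes constructed below. Identities such as~\eqref{eqHJ} persist under the extension.

\begin{lemma}\label{lemZ}
There are analytic functions $a_0,a_1,\dots$ such that, for every $m$, and for $z=\zeta+i\vartheta$ with $|\vartheta|\le n^{-1/20}$,
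\[
Z_n(z)=e^{n\Lambda(z)}\sum_{j=0}^ma_j(z)n^{-j}+O\big(n^{-m-1}e^{n\Lambda(\zeta)}\big)\,.
\]
Moreover $a_0(\zeta)=e^\kappa\big(\det\nabla^2\Lambda(\zeta)/\det\partial_\beta\xi_0\big)^{1/2}$, where $\kappa$ and $\partial_\beta\xi_0$ are as in~\eqref{eqC} at the point $y(\zeta)$.
\end{lemma}
\begin{proof}
\emph{An approximate solution.} Write $W=W_\zeta$, $u_a=\mu_ae^{V_aW}$ and $V=\sum_au_aV_a$. The integral curves of $V$ are the extremals. For a smooth function $A$, Taylor's theorem and~\eqref{eqHJ} give
\[
\sum_a\mu_ae^{(W(S_a^\eps x)-W(x))/\eps}A(S_a^\eps x)=A+\eps(VA+bA)+\eps^2L_2A+\eps^3L_3A+\cdots.
\]
The $L_k$ are differential operators with analytic coefficients, and
\[
b=\sum_au_a\Big(\nabla W\cdot V_a'+\tfrac12\nabla^2W(V_a,V_a)\Big).
\]
Solve the equations $(V+b)A_j=-\sum_{k=2}^{j+1}L_kA_{j+1-k}$ along the extremals, with $A_0=1$ and $A_1=A_2=\dots=0$ at time $1$. The solutions are analytic in $(x,\zeta)$. Continuing to complex $z$, we find that $\psi=e^{nW_z}\sum_{j\le m}A_jn^{-j}$ satisfies
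\begin{equation}\label{eqApprox}
\sum_a\mu_a\psi(S_a^{1/n}x)=\psi(x)+O\big(n^{-m-2}|e^{nW_z(x)}|\big)\,.
\end{equation}
Let $\cT_\eta=\{x:0\le x_0\le1,\ |x-\gamma(x_0)|\le\eta\}$. We choose $\eta$ and $\rho$ so small that $\cT_{2\eta}$ lies well inside the foliated region.

\emph{A maximum principle.} We claim that $f=\operatorname{Re}W_z-W_\zeta$ is non-positive on $\cT_{2\eta}$. By~\eqref{eqHJ} for $z$ and the triangle inequality, $\sum_au_ae^{V_af}\ge1$. Equivalently,
\[
\sum_au_ak_aV_af\ge0,\qquad\text{where }k_a=\int_0^1e^{sV_af}\,ds=1+O(|\vartheta|)\,.
\]
So $f$ is non-decreasing along a vector field that is within $O(|\vartheta|)$ of $V$. Its trajectories from $\cT_{2\eta}$ stay in the foliated region until time $1$, where $f=0$. This proves the claim.

\emph{Summation.} We have $M(x)+W_0(x)\le\Lambda(0)$, and equality forces $x\in\gamma$ because the optimal control is unique. By upper semicontinuity, there is a uniform gap on the shell $\eta/2\le|x-\gamma(x_0)|\le2\eta$. So by~\eqref{eqCrude}, if $\rho$ is small, the sum of $p(g)e^{nW_\zeta(\bar g)}$ over this shell is $O(e^{n\Lambda(\zeta)-cn})$. Define
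\[
\Sigma_i=\sum_{g_0=i,\ \bar g\in\cT_\eta}p(g)\psi(\bar g),\qquad\Sigma_i^*=\sum_{g_0=i,\ \bar g\in\cT_\eta}p(g)e^{nW_\zeta(\bar g)}\,.
\]
A single step can enter or leave $\cT_\eta$ only within the shell. Hence~\eqref{eqHJ}, \eqref{eqApprox} and the maximum principle give
\begin{align*}
\Sigma^*_{i+1}&\le(1+C/n)\Sigma_i^*+O(e^{n\Lambda(\zeta)-cn}),\\
\Sigma_{i+1}-\Sigma_i&=O(n^{-m-2}\Sigma_i^*)+O(e^{n\Lambda(\zeta)-cn}).
\end{align*}
Since $\Sigma_0^*=e^{n\Lambda(\zeta)}$, the first line gives $\Sigma_i^*=O(e^{n\Lambda(\zeta)})$ for $i\le n$. The second then gives $\Sigma_n=\psi(0)+O(n^{-m-1}e^{n\Lambda(\zeta)})$. By~\eqref{eqTouch} and~\eqref{eqCrude}, we also have $Z_n(z)-\Sigma_n=O(e^{n\Lambda(\zeta)-cn})$. This is the expansion, with $a_j=A_j(0)$.

\emph{The leading coefficient.} We have $a_0=\exp\int_0^1b\,dt$, taken along the extremal through $0$. Each $V_a$ is divergence free, so $\dv V=\sum_au_aV_aV_aW$. Therefore $\int b=\kappa+\frac12\int\dv V$. By Liouville's formula, $\exp(-\int\dv V)$ is the determinant of
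\[
D_y\big[\xi_0(y,\nabla\phi_\zeta(y))\big]=\partial_y\xi_0+\partial_\beta\xi_0\,\nabla^2\phi\,.
\]
Differentiating $\xi_0(y,\nabla M(y))=0$ gives $\partial_y\xi_0=-\partial_\beta\xi_0\,\nabla^2M$. By Lemma~\ref{lemTame}, the matrix above is $\partial_\beta\xi_0\,(\nabla^2\Lambda)^{-1}$, and the formula for $a_0$ follows.
\end{proof}

\section{The local CLT}\label{secCLT}

We estimate the last factor of~\eqref{eqExact} by Fourier inversion. For $\theta\in[-1/2,1/2]^D$ and $r\ge1$, put
\[
\Theta_r=\max\{|\theta_j|n^{\omega_j-r}:1\le j\le D,\ \omega_j\ge r\},
\]
where an empty maximum is $0$. Lemma~\ref{lemZ} covers the major arc $\Theta_1\le n^{-1/10}$. The goal of this section is the following bound on the minor arcs.

\begin{lemma}\label{lemMinor}
If $\Theta_1\ge n^{-1/10}$, then $\E_\nu\,e^{2\pi i\theta\cdot g(w)}=O(n^{-m})$ for every $m$.
\end{lemma}

\subsection{Preliminaries}

The first lemma provides the local moves. The second shows that they detect every frequency.

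\begin{lemma}\label{lemOre}
If $v\in\Gamma$ and $v_0=0$, then there are words $\mathbf a,\mathbf b$ of equal length with $g(\mathbf a)=v\,g(\mathbf b)$.
\end{lemma}
\begin{proof}
This is the classical argument for the Ore condition. Let $S$ be the monoid of values of words, and let $s,s'\in S$. The $2^k$ products of $k$ factors from $\{s,s'\}$ take only polynomially many values, so two of them agree when $k$ is large. Cancelling their common prefix gives $sx=s'x'$ with $x,x'\in S$. Thus $S^{-1}S\subset SS^{-1}$. So $SS^{-1}$ is a subgroup, and it contains the generators. Hence $v=g(\mathbf a)g(\mathbf b)^{-1}$ for some words. Their lengths agree because $v_0=0$.
\end{proof}

\begin{lemma}\label{lemSpan}
For each $r\ge1$, the vectors $\Ad_{\gamma(t)}v-v$, with $v\in\fg_r^0$ and $t\in[0,1]$, span $\fg_{>r}$.
\end{lemma}
\begin{proof}
These vectors lie in $\fg_{>r}$. So they span it provided that the spaces $\Ad_{\gamma(t)}\fg_r^0$ span $\fg_r^0\oplus\fg_{>r}$. For $r=1$, this proviso is the regularity of $u_\alpha$. Next,
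\[
\frac{d}{dt}\Ad_{\gamma(t)}v=\Ad_{\gamma(t)}\Big[\sum_au_ae_a,\,v\Big]\in\Ad_{\gamma(t)}\fg_{r+1}\,.
\]
So the conclusion for $r$ implies the proviso for $r+1$.
\end{proof}

\subsection{Bounding the minor arcs}

\begin{proof}[Proof of Lemma~\ref{lemMinor}]
Let $r$ be the largest integer with $\Theta_r\ge n^{-1/10}$. Put
\[
\tau=\max_{\omega_j=r}|\theta_j|,\qquad\Xi=n\Theta_{r+1},\qquad\sigma=\min(1,\Theta_r)\,.
\]
Then $\Theta_r=\max(\tau,\Xi)$, $\Xi<n^{9/10}$ and $\sigma\ge n^{-1/10}$.

\emph{Step 1: the effect of one move.} Let $v$ be the $i$th coordinate vector, where $i\ge1$ and $\omega_i=r$. We regard it as an element of both $\Gamma$ and $\fg_r^0$. Take a word of length $n$ and value $g$, and insert $v$ after a prefix of value $x$. The phase $\theta\cdot g$ changes by
\[
\Delta(x,g)=\theta\cdot(xvx^{-1}g-g)\,.
\]
The $j$th coordinate of $xvx^{-1}g-g$ has weighted degree at most $\omega_j$ in $(x,v,g)$, and it vanishes at $v=0$. So it is $0$ when $\omega_j<r$, and it is $v_j$ when $\omega_j=r$. When $\omega_j>r$, it has degree at most $\omega_j-r$ in $(x,g)$, and its top part is the $j$th coordinate of $\sR_g\Ad_xv$. Hence
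\begin{equation}\label{eqDelta}
\Delta(x,g)=\theta_i+\chi\cdot\sR_{\bar g}\Ad_{\bar x}v+O(\Xi/n)\,,
\end{equation}
where $\chi_j=\theta_jn^{\omega_j-r}$ for $\omega_j>r$, and $\chi_j=0$ otherwise. Note that $|\chi|_\infty=\Xi$.

We now choose $i$. Let $c_*$ be a small constant.
\begin{itemize}
\item If $\Xi\le c_*\tau$, choose $i$ with $|\theta_i|=\tau$. Then~\eqref{eqDelta} gives $\|\Delta\|\ge\tau/2=\sigma/2$ at every position of every word.
\item If $\Xi>c_*\tau$, then $\Xi\ge c_*\Theta_r$. By Lemma~\ref{lemSpan} and compactness, we can choose $i$ and $t_*\in[0,1]$ with
\begin{equation}\label{eqOsc}
\big|\chi\cdot\sR_\alpha(\Ad_{\gamma(t_*)}v-v)\big|\ge c\,\Xi\,.
\end{equation}
\end{itemize}
Take $\mathbf a$ and $\mathbf b$ from Lemma~\ref{lemOre}. Cut the positions into consecutive \emph{blocks} of length $|\mathbf b|=O(1)$. Group the blocks into \emph{runs} of $\lceil n^{1/20}\rceil$ blocks each, ignoring any remainder.

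\emph{Step 2: most words admit many useful moves.} Let $\eta'>0$ be a small constant. Call $w$ \emph{typical} if all its rescaled prefixes lie in $\cT_{\eta'}$, and at least a proportion $c$ of the blocks in every run equal $\mathbf b$.

We claim that $w$ is typical with $\nu$-probability $1-O(e^{-n^c})$. The function $M(x)+M(x^{-1}*y)-\phi(y)$ is at most $\Lambda(0)$, with equality only if $x\in\gamma$. Also $Z_n(\zeta)\ge ce^{n\Lambda(\zeta)}$, by Lemma~\ref{lemZ}. So for small $\rho$, Lemma~\ref{lemCrude} shows that the first condition fails with exponentially small probability. Changing one block changes $\bar g(w)$ by $O(1/n)$, and so changes $\nu(w)$ by a bounded factor. Thus each block equals $\mathbf b$ with probability bounded below, conditionally on all other letters. The second condition follows by Chernoff's bound.

Call a block of $w$ \emph{useful} if it equals $\mathbf b$ and $\|\Delta(x,g(w))\|\ge c\sigma$, where $x$ is the value of the prefix before it. We claim that a typical word has at least $cn$ useful blocks. This is clear in the first case of Step~1.

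In the second case, view $\Delta$ as a function of the length of the prefix, and interpolate it linearly. By~\eqref{eqDelta}, its Lipschitz constant is $O(\Xi/n)$. By~\eqref{eqOsc}, if $\eta'$ is small, its range contains an interval of length $c\,\Xi$. At least half of that interval is at distance $c\sigma$ or more from $\Z$. So $\|\Delta\|\ge c\sigma$ on a set of positions of measure $cn$, and this set meets a positive proportion of the runs. Within one run, $\Delta$ varies by $O(n^{1/20}\Xi/n)=o(\sigma)$. The claim follows.

\emph{Step 3: cubes of words.} Put $k=n^{1/40}\sigma^{-2}$. Independently of $w$, select each block with probability $k/n$. If $w$ is typical, then with probability $1-O(e^{-ck})$ at most $2k$ blocks are selected, and at least $ck$ of them are useful. Call $w$ \emph{good} for the selection if these two bounds hold.

Given the selection, call two words equivalent if they differ only by exchanging $\mathbf a$ and $\mathbf b$ in selected blocks. The equivalence classes are discrete cubes. On average over the selection, the cubes without a good word have total $\nu$-measure $O(e^{-n^c})$. So it suffices to bound the conditional expectation of $e^{2\pi i\theta\cdot g}$ on a cube that contains a good word $w$.

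Use coordinates $\epsilon_l\in\{0,1\}$ on this cube, recording which blocks differ from $w$. Expand the $j$th coordinate of the value as a multilinear polynomial in $\epsilon$. A coefficient of degree $d$ is a $d$-fold difference of the $j$th coordinate of a product
\[
y^{(0)}v^{(1)}y^{(1)}\cdots v^{(d)}y^{(d)}.
\]
Here the $y^{(l)}$ are values of segments of $w$, and each $v^{(l)}$ switches between the identity and one of $v^{\pm1}$. Only monomials that involve every $v^{(l)}$ survive the differencing. The coordinates of $v^{\pm1}$ of weight less than $r$ vanish. So the coefficient is $O(n^{\omega_j-dr})$, and it is $0$ if $dr>\omega_j$.

It follows that $\theta\cdot g$ and $\log\nu$ are polynomials of bounded degree in $\epsilon$. The degree $d$ coefficients of $\theta\cdot g$ are $O(\Xi n^{1-d})$ for $d\ge2$. Those of $\log\nu$ are $O(n^{1-d})$ for $d\ge1$, because $\phi_\zeta$ is quadratic. Thus, up to a constant factor,
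\[
\nu\,e^{2\pi i\theta\cdot g}=\exp\Big(\sum_l(b_l+2\pi i\Delta_l)\epsilon_l+E(\epsilon)\Big).
\]
The $b_l$ are real and bounded, and $\|\Delta_l\|\ge c\sigma$ for at least $ck$ indices $l$. The absolute values of the coefficients of $E$ sum to
\[
O\big(k^2(1+\Xi)/n\big)=O(n^{-1/20}).
\]
For the last bound, note that $k^2=n^{1/20}$ if $\Theta_r\ge1$, while $\Xi\le1$ and $k^2\le n^{9/20}$ otherwise.

We finish with a device of Berkowitz~\cite{Ber}. Work with the product measure proportional to $\exp(\sum b_l\epsilon_l)$. Its normalizing constant agrees with that of $\nu$ on the cube up to a factor $1+o(1)$. Replace $e^E$ by a Taylor polynomial, with error $O(n^{-m})$. The result is a combination of monomials, each involving $O(1)$ variables, and the absolute values of the coefficients have bounded sum. For each monomial, the useful blocks that it does not involve give independent factors of modulus at most $1-c\sigma^2$. Their product is $O(e^{-ck\sigma^2})=O(e^{-cn^{1/40}})$.
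\end{proof}

\subsection{Combining the estimates}

\begin{proof}[Proof of Theorem~\ref{thmMain}]
Let $\bar g=y(\zeta)=\nabla\Lambda(\zeta)$, and put $\vartheta_j=2\pi n^{\omega_j-1}\theta_j$. By~\eqref{eqExact} and Fourier inversion,
\[
p(g)e^{-nM(\bar g)}=e^{-n\Lambda(\zeta)}\int_{[-1/2,1/2]^D}Z_n(\zeta+i\vartheta)\,e^{-in\vartheta\cdot\bar g}\,d\theta\,.
\]
By Lemmas~\ref{lemZ} and~\ref{lemMinor}, for any $m$ this equals
\[
\frac{n^{D-Q}}{(2\pi)^D}\int_{|\vartheta|_\infty\le2\pi n^{-1/10}}e^{n(\Lambda(\zeta+i\vartheta)-\Lambda(\zeta)-i\vartheta\cdot\nabla\Lambda(\zeta))}\sum_{j\le m}\frac{a_j(\zeta+i\vartheta)}{n^j}\,d\vartheta+O(n^{-m})\,.
\]
The Hessian $\nabla^2\Lambda(\zeta)$ is positive definite. Laplace's method therefore gives $n^{D/2-Q}$ times an expansion in powers of $1/n$, with coefficients analytic in $\zeta$. The first coefficient is $(2\pi)^{-D/2}a_0(\zeta)(\det\nabla^2\Lambda(\zeta))^{-1/2}$, which is~\eqref{eqC}.

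Each rational point equals $\bar g$ for infinitely many $n$. So the coefficients do not depend on the local choices, and compactness gives the stated uniformity.
\end{proof}

\section{Limit shapes and phase transitions}\label{secShape}

\begin{proof}[Proof of Theorem~\ref{thmShape}]
The words of value $g$ that have a prefix of value $g'$ have total weight $p(g')p(g'^{-1}g)$. We have $M(x)+M(x^{-1}*\alpha)\le M(\alpha)$, with equality only on $\gamma_{u_\alpha}$. By upper semicontinuity and Lemma~\ref{lemCrude}, the words that violate the conclusion have weight $O(e^{nM(\alpha)-cn})$. By Theorem~\ref{thmMain}, $p(g)=e^{nM(\alpha)+o(n)}$.
\end{proof}

The next proof uses Molchanov's midpoint method~\cite{Mol,BBN}.

\begin{proof}[Proof of Theorem~\ref{thmCut}]
On the hyperplane $x_0=1/2$, put $\Psi(x)=M(x)+M(x^{-1}*\alpha)$. Its maximum is $M(\alpha)$, attained on the compact set of midpoints of optimal paths.

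Let $x$ be such a midpoint. The optimal path through $x$ is analytic and regular, so each of its halves is regular. Apply Lemma~\ref{lemMinorant} to the second half. Together with the inequality $M(x')\le M(\alpha)-M(x'^{-1}*\alpha)$, this gives a smooth function that touches $M$ from above at $x$. By Lemma~\ref{lemTame}, $\delta_2x$ is tame. In the same way, $\delta_2(x^{-1}*\alpha)$ is tame. So $\Psi$ is analytic on a compact neighborhood $U$ of the set of midpoints.

Write $p(g)=\sum p(g')p(g'^{-1}g)$, summed over $g'$ with $g'_0=\lfloor n/2\rfloor$. By Lemma~\ref{lemCrude}, the terms away from the midpoints contribute $O(e^{nM(\alpha)-cn})$. Theorem~\ref{thmMain} applies to both factors of the other terms. The points $\bar g'$ form a lattice whose cells have volume $n^{-Q}$ and diameter $O(1/n)$. Hence the main terms sum to a quantity of order
\[
n^{D-Q}\int_Ue^{n\Psi(x)}\,dx\,.
\]
If an analytic function $\Psi$ attains its maximum only in the interior of $U$, then $\int_Ue^{n\Psi}\asymp n^{-\varrho}(\log n)^ke^{n\max\Psi}$ for some rational $\varrho\ge0$ and integer $k\ge0$ \cite[Chapter~7]{AGV}. A ball of radius $n^{-1/2}$ about a maximum shows that $\varrho\le D/2$.
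\end{proof}

\section{Verifying Assumption~\ref{assTame}}\label{secDense}

We adapt the argument of Rifford and Tr\'elat~\cite{RT} and Agrachev~\cite{Ag} for sub-Riemannian distances. Those distances are continuous, whereas we only know that $M$ is upper semicontinuous. The next lemma takes the place of continuity.

\begin{lemma}\label{lemQuasi}
Let $\alpha\in\cF$ and $\eps>0$. Within distance $\eps$ of $\alpha$ there is a non-empty open subset of $\R^D$ on which $M>M(\alpha)-\eps$.
\end{lemma}
\begin{proof}
We first find a regular control. Among paths of all durations, choose one for which the span $E$ of the spaces $\Ad_{\gamma(t)}\fg_1^0$ has the largest dimension. Let $x$ be its endpoint. Prolonging the path cannot enlarge $E$. So $\Ad_{x*y}\fg_1^0\subset E$ whenever
\[
y=\exp(t_1e_{a_1})*\dots*\exp(t_ke_{a_k})\qquad\text{with all }t_j\ge0.
\]
The condition is polynomial in the $t_j$, so it holds for all real $t_j$. These products exhaust the group, because the $e_a$ generate $\fg$. Thus $E$ contains the ideal generated by $\fg_1^0$, which is $\fg^0$. Rescaling time gives a regular control $u^\circ$ on $[0,1]$.

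Regularity is the non-vanishing of a Gram determinant that is polynomial in $u$. So all but finitely many points of any segment through a regular control are regular. Moving $u^\circ$ towards the uniform control, we may assume that its components are bounded away from $0$. Now let $u$ be a maximizer for $M(\alpha)$, and apply Lemma~\ref{lemMinorant} to $(1-s)u+su^\circ$ for a suitable small $s>0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmDense}]
The tame set is open by definition, and analyticity is part of Lemma~\ref{lemTame}. By Lemmas~\ref{lemTame} and~\ref{lemQuasi}, it remains to show the following. Every non-empty open $O\subset\R^D$ contained in $\cF$ contains an exposed point whose maximizer is regular.

Choose an exposed $\alpha\in O$ for which $T=T_{u_\alpha}$ has the largest possible rank $k$, and suppose that $k<D$. By Lemma~\ref{lemQuasi}, there are non-empty open sets $O_j\subset O$, within $1/j$ of $\alpha$, on which $M>M(\alpha)-1/j$.

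Let $\alpha_j\in O_j$ be any exposed points, and write $u^j$ for their maximizers. Every weak limit point of $(u^j)$ is a maximizer for $M(\alpha)$. So $u^j\to u_\alpha$ weakly, and $T_{u^j}\to T$. For large $j$ the rank of $T_{u^j}$ is exactly $k$, so $\ker T_{u^j}\to\ker T$.

Choose $\beta_j\perp\ker T_{u^j}$ satisfying~\eqref{eqEL} for $u^j$. We claim that $(\beta_j)$ is bounded. Otherwise, along a subsequence, $|\beta_j|\to\infty$ and $\beta_j/|\beta_j|\to\beta$ with $T\beta\ne0$. By~\eqref{eqEL}, some component of $u^j$ then tends to $0$ on an interval. This is impossible, because $u_\alpha$ is positive.

The points $\alpha_j$ were arbitrary. So for some $j$, all exposed points of $O_j$ are endpoints of extremals from $0$ whose initial covectors lie in one compact set. Let $\mathcal E:\R^D\to\R^D$ send the initial covector of an extremal from $0$ to its endpoint. This map is smooth and factors through $\Phi$, so it is singular whenever the control is not regular. By Sard's theorem, the exposed points of $O_j$ lie in a compact null set. This contradicts their density.
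\end{proof}

\begin{proof}[Proof of Corollary~\ref{corYoung}]
An upward step from $(x,y)$ adds $\binom{x}{k+1}\binom yl$ to $m_{kl}$. Allow backward steps as well, with the opposite sign. Concatenate two paths with data $(X,Y,m)$ and $(X',Y',m')$. By Vandermonde's identity, the new value of $m_{kl}$ is
\[
m_{kl}+\sum_{k'\le k,\ l'\le l}\binom{X}{k-k'}\binom{Y}{l-l'}m'_{k'l'}+\binom{X}{k+1}\sum_{l'\le l}\binom{Y}{l-l'}\binom{Y'}{l'+1}\,.
\]
In the coordinates $(X+Y,Y,m)$, this is a law of the form~\eqref{eqLaw}, in which $m_{kl}$ has weight $k+l+2$.

A loop around the cell $(i,j)$ has $m_{kl}=\binom ik\binom jl$. For $(i,j)\in J$ these vectors form a unitriangular matrix, so $R$ and $U$ generate all of $\Z^{2+|J|}$. The limiting vector fields are
\[
V_R=\partial_x,\qquad V_U=\partial_y+\sum_{(k,l)\in J}\frac{x^{k+1}y^l}{(k+1)!\,l!}\,\partial_{m_{kl}}\,.
\]
Their iterated brackets at $0$ include every $\partial_{m_{kl}}$, so $\fg_1$ generates $\fg$. Theorems~\ref{thmMain} and~\ref{thmDense} now give the first assertion.

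Let $J=\{(k,0):k<d\}$, and let $\alpha$ be interior to $\cF$. The constraints fix the width $A\in(0,1)$ of the rectangle and the moments $N_j=\int x^j\,dy$ along the path, for $0\le j\le d$. The vector $(N_j)$ is interior to the cone of moments of measures on $[0,A]$. Consider polynomials $P=\sum_{j\le d}\beta_jx^j$ that are non-negative on $[0,A]$, and put
\[
F(P)=\sum_j\beta_jN_j-\int_0^A\log(1-e^{-P(x)})\,dx\,.
\]
This function is lower semicontinuous and at least $c|\beta|$, so it has a minimizer $P$. If $P$ had a zero in $[0,A]$, then $\int_0^A(e^P-1)^{-1}$ would diverge, and adding a small constant to $P$ would decrease $F$. So $P>0$, and the first-order conditions read
\[
\int_0^A\frac{x^j}{e^{P(x)}-1}\,dx=N_j\qquad(0\le j\le d).
\]
The derivative of this system in $\beta$ is negative definite. Hence $P$ depends analytically on $\alpha$.

Finally, Gibbs' inequality gives $h(u)\le u_UP(x)-u_R\log(1-e^{-P(x)})$. Integrating along any feasible path gives $H(u)\le F(P)$. Equality holds for the feasible path of slope $(e^{P}-1)^{-1}$. Thus $M(\alpha)=F(P)$ is analytic, and $\alpha$ is tame.
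\end{proof}

\end{document}
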